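\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\newcommand{\leps}{\lessapprox}
\newcommand{\LS}{\mathcal{LS}}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Square functions for elliptic hypersurfaces]
{On square functions for plate decompositions of elliptic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the reverse square function inequality, in the conjectured range
$2\le p\le \frac{2d}{d-1}$, for every compact $C^{2,\gamma}$ hypersurface in
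$\bbR^d$ with positive principal curvatures. For smooth surfaces of this kind
we obtain the restriction and Bochner--Riesz conjectures in all dimensions,
and sharp local smoothing for the associated dispersive equations. The input is
OpenAI's recent local smoothing theorem, which concerns the circular cone.
Independently of that theorem, we show that the restriction conjecture for a
single positively curved hypersurface implies the square function inequality
for all of them.
\end{abstract}

\maketitle

\section{Introduction}

Let $S\subset\bbR^d$, $d\ge2$, be the closure of a nonempty, relatively compact
open piece of a hypersurface of class $C^{2,\gamma}$, $0<\gamma\le1$, with unit
normal $\nu$. We call $S$ {\it elliptic} if its second fundamental form is
definite at every point. Given $A\ge1$, a small $\delta>0$ and
$\sqrt\delta$-separated points $\zeta_k\in S$, define the plates
\begin{equation}\label{plates}
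B_k^{(\delta)}=\big\{\zeta\in\bbR^d:\ |\zeta-\zeta_k|\le A\sqrt\delta,\ \
|(\zeta-\zeta_k)\cdot\nu(\zeta_k)|\le A\delta\big\}.
\end{equation}
The square function inequality for $S$ states that, for all $A$ and all
$\eps>0$,
\begin{equation}\label{sq}
\Big\|\sum_k f_k\Big\|_p\le C_{\eps,A}\,\delta^{-\eps}
\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p
\quad\text{if }\supp\widehat{f_k}\subset B_k^{(\delta)}.
\end{equation}
Put
\begin{equation}\label{pd}
p_d=\frac{2d}{d-1},\qquad \alpha(p)=d\Big|\frac12-\frac1p\Big|-\frac12 .
\end{equation}
Taking the $\widehat{f_k}$ to be bump functions shows that \eqref{sq} fails for
$p>p_d$. The conjectured range is $2\le p\le p_d$.

For $d=2$ the inequality goes back to Fefferman \cite{F} and C\'ordoba
\cite{Co}. In higher dimensions, Garrig\'os and Seeger \cite{GS} obtained
versions with a loss of a power of $\delta$, for spheres and cones, and used
them to enlarge the range of Wolff's inequality \cite{W}. The sharp form of
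Wolff's inequality is the decoupling theorem of Bourgain and Demeter \cite{BD},
and the analogue of \eqref{sq} for the cone in $\bbR^3$ is due to Guth, Wang and
Zhang \cite{GWZ}. Very recently OpenAI (\cite{O1} for $d=3$, \cite{O3} for all
$d$; see also the exposition \cite{Wa}) proved Sogge's local smoothing
conjecture: for all $\eps>0$,
\begin{equation}\label{wave}
\Big(\int_1^2\big\|e^{it\sqrt{-\Delta}}F\big\|_{L^p(\bbR^d)}^p\,dt\Big)^{1/p}
\le C_\eps\|F\|_{L^p_\eps(\bbR^d)},\qquad p=p_d .
\end{equation}
By \cite{So} and \cite{Ta}, this settles the Bochner--Riesz problem for the
ball and the restriction problem for the sphere. Using \eqref{wave} together
with the auxiliary construction in its proof, Temur \cite{Te1,Te2} then obtained
the square function inequality for circular cones and elliptic quadrics.

These theorems are about quadratic surfaces. For Wolff's inequality one passes
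from a quadric to a general elliptic surface by an induction on scales
(\cite{PS}, \cite{GS}, \cite{BD}), in which each cap is compared with its own
osculating paraboloid. That argument does not apply to \eqref{sq}, since the
square function couples the caps. The restriction problem for general positively
curved surfaces in $\bbR^3$ is treated in \cite{O2}. For $d\ge4$ we know only of
partial ranges in the restriction and Bochner--Riesz problems for such surfaces;
see \cite{GHI}, \cite{HZ}, \cite{GOWWZ}, \cite{WW} for the methods. Here we
obtain the full range for all elliptic surfaces (see Table \ref{table}).

\begin{table}[h]
\centering
\begin{tabular}{|c|l|l|l|}\hline
Dimension & \eqref{sq}, quadrics & \eqref{sq}, general $S$ & Restriction, general $S$\\ \hline
$d=2$ & \cite{F}, \cite{Co} & classical & classical\\ \hline
$d=3$ & \cite{Te2} & Theorem \ref{main} & \cite{O2}\\ \hline
$d\ge4$ & \cite{Te2} & Theorem \ref{main} & Corollary \ref{cor}\\ \hline
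\end{tabular}
\medskip
\caption{Results in the full conjectured range.}\label{table}
\end{table}

\begin{theorem}\label{main}
Let $d\ge2$ and let $S\subset\bbR^d$ be elliptic. Then \eqref{sq} holds for
$2\le p\le p_d$.
\end{theorem}

We list the main consequences. Write
$E_Sh(z)=\int_Se^{iz\cdot\zeta}h(\zeta)\,d\sigma(\zeta)$, where $d\sigma$ is
surface measure.

\begin{corollary}\label{cor}
Let $d\ge2$.
\begin{enumerate}[\rm(i)]
\item If $S$ is smooth and elliptic, then
$\|E_Sh\|_{L^q(\bbR^d)}\lc\|h\|_{L^q(S)}$ for all $q>p_d$.

\item For such $S$, the extension operator of the cone
$\Gamma=\{s(\zeta,1):\zeta\in S,\ 1\le s\le2\}$ maps $L^q(\Gamma)$ to
$L^q(\bbR^{d+1})$ for all $q>p_d$.

\item Let $\phi$ be real and smooth on an open set $\Omega\subset\bbR^{d-1}$,
with positive definite Hessian, and let $\chi\in C_0^\infty(\Omega)$. Then, for
$2\le p\le\infty$, $R\ge1$ and $\eps>0$,
\begin{equation}\label{disp}
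\big\|e^{it\phi(D)}\chi(D)g\big\|_{L^p(\bbR^{d-1}\times[-R,R])}
\le C_\eps R^{\frac1p+\max\{\alpha(p),0\}+\eps}\|g\|_p .
\end{equation}

\item Let $\rho$ be the Minkowski functional of a convex body in $\bbR^d$ which
contains the origin in its interior and has a smooth boundary with nonvanishing
Gaussian curvature. Then $(1-\rho)_+^\lambda$ is a Fourier multiplier of
$L^p(\bbR^d)$ for $1\le p\le\infty$ and $\lambda>\max\{\alpha(p),0\}$.
\end{enumerate}
\end{corollary}

Part (iii) includes the fractional Schr\"odinger groups $e^{it|D|^a}$, $a>1$,
considered in \cite{RS}.

Theorem \ref{main} and Corollary \ref{cor} depend on the recent manuscript
\cite{O3}. We use only its statement \eqref{wave}, and only at the end of
\S\ref{five}. The remaining work goes into the next theorem, which does not
depend on \cite{O3}.

\begin{theorem}\label{equiv}
Let $d\ge2$ and $p=p_d$. The following statements are equivalent.
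\begin{enumerate}[\rm(a)]
\item There is a smooth elliptic $S\subset\bbR^d$ such that, for all $\eps>0$
and $R\ge1$,
\begin{equation}\label{locext}
\|E_Sh\|_{L^p(\{|z|\le R\})}\le C_\eps R^\eps\|h\|_{L^p(S)} .
\end{equation}
\item Inequality \eqref{disp} holds for $\phi(\xi)=|\xi|^2/2$ and all
$\chi\in C_0^\infty(\bbR^{d-1})$.
\item Inequality \eqref{sq} holds for every elliptic $S\subset\bbR^d$ and every
exponent in $[2,p_d]$.
\end{enumerate}
Each of them implies all assertions of Corollary \ref{cor}.
\end{theorem}

Statement (a) is the local form of the restriction conjecture. The implication
(a)$\Rightarrow$(b) is essentially due to Rogers \cite{R}, and
(c)$\Rightarrow$(a) follows Carbery \cite{Ca2}. The new implication is
(b)$\Rightarrow$(c). It shows, in particular, that the restriction conjecture
for the sphere implies the Bochner--Riesz conjecture for the ball. This is the
converse of Tao's theorem \cite{Ta}; for paraboloids such a converse was found
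in \cite{Ca1}.

The proof of (b)$\Rightarrow$(c) has two steps. In \S\ref{two} we deduce from
decoupling that, at most times, nearly all the mass of a Schr\"odinger wave lies
at points where the wave is not much larger than its square function. In
\S\ref{three} we restart the equation at such a time. The part which is
dominated by the square function is handled by (b). The remainder has much less
mass, and we repeat the procedure for it. This gives \eqref{sq} for the
paraboloid.

The second step, in \S\ref{four}, uses the fact that a square function does not
change if its terms are multiplied by different characters. We may therefore
translate each cap of $S$ to the point of one fixed paraboloid which has the
same normal, and then reassemble the caps with random signs. A bounded number of
such steps gives \eqref{sq} for $S$.

\medskip
\noindent{\it Remark:} For quadrics, Theorem \ref{main} is Temur's result, which
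could replace \S\S\ref{two}--\ref{three} in the proof of that theorem. Our
method does not reach surfaces with curvatures of both signs. Nor does it give
local smoothing for noncircular cones, because translations cannot move the
normals of one cone onto those of another.

\medskip
\noindent{\it Notation.} We set $n=d-1$ and write $z=(x,t)$ and
$\zeta=(\xi,\tau)$ for points of $\bbR^n\times\bbR$. We put
$U(t)=e^{it|D|^2/2}$, $X_R=\bbR^n\times[-R,R]$ and $r=\sqrt R$. The notation
$X\lc Y$ means $X\le CY$, while $X\leps Y$ means that $X\le C_\eps R^\eps Y$ (or
$X\le C_\eps\delta^{-\eps}Y$) for each $\eps>0$. Constants may depend on $d$,
$p$, $A$, the surface, the cutoffs and other parameters declared to be fixed,
but not on $R$, $\delta$ or the functions being estimated.

\section{The weighted decoupling estimate}\label{two}

We begin with some standard facts. For $s\ge1$ let
$\omega_s(x)=c_ns^{-n}(1+|x|/s)^{-d}$, normalized so that
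$\int_{\bbR^n}\omega_s=1$. For $s'\ge s$ we have
\begin{equation}\label{omega}
\omega_s(x+y)\le(1+|y|/s)^d\omega_s(x),\qquad
\omega_s\le (s'/s)^n\omega_{s'},\qquad
\omega_{s'}*\omega_s\approx\omega_{s'} .
\end{equation}
For $2\le p<\infty$ define
\[
\|g\|_{p,s}=\big\|(|g|^2*\omega_s)^{1/2}\big\|_{L^p(\bbR^n)} .
\]
By \eqref{omega} and the inequalities of Young and Cauchy--Schwarz,
\begin{equation}\label{mono}
\|g\|_{p,s'}\lc\|g\|_{p,s}\le\|g\|_p,\qquad
\|\chi(D)g\|_{p,s}\lc\|g\|_{p,s}
\end{equation}
for $s'\ge s$ and fixed $\chi\in C_0^\infty$. Choose
$\beta\in C_0^\infty((-1,1)^n)$ with $\sum_{k\in\bbZ^n}\beta(\cdot-k)=1$, and
let $P_k=\beta(rD-k)$.

\begin{lemma}\label{basic}
{\rm(i)} If the points $\xi_k$ are $r^{-1}$-separated and $\widehat{g_k}$ is
supported where $|\xi-\xi_k|\le A/r$, then
$\|\sum_kg_k\|_{p,r}\lc\|(\sum_k|g_k|^2)^{1/2}\|_p$.

{\rm(ii)} $\sum_k|P_kg|^2\lc|g|^2*\omega_r$.

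{\rm(iii)} Suppose that $\widehat h$ is supported where $|\xi-\xi_0|\le A/r$,
and that $\phi$ is real and smooth on the double of this ball, with bounded
derivatives of all orders $\ge2$. Then
\[
|e^{it\phi(D)}h(x)|^2\lc(1+|t|/R)^{2d}\,(|h|^2*\omega_r)(x+t\nabla\phi(\xi_0)).
\]
\end{lemma}

\begin{proof}
Take $\psi\in\cS(\bbR^n)$ with $|\psi|\ge1$ on the unit ball and
$\widehat\psi$ compactly supported. For each $x$ the functions
$g_k\,\psi((\cdot-x)/r)$ have spectra with bounded overlap. Hence
\[
r^{-n}\int_{|y-x|\le r}\Big|\sum_kg_k(y)\Big|^2dy\lc
\sum_k(|g_k|^2*\omega_r)(x).
\]
Convolving with $\omega_r$ and taking $L^{p/2}$ norms gives (i).

The numbers $P_kg(x)=\int\check\beta(y)g(x-ry)e^{ik\cdot y}dy$ are, up to a
constant, the Fourier coefficients of the periodization of
$\check\beta(y)g(x-ry)$. Thus (ii) follows from Parseval's identity and the
Cauchy--Schwarz inequality.

For (iii), write $e^{it\phi(D)}h$ as the convolution of $h$ with a kernel whose
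multiplier is smoothly cut off to the double ball. Substitute $\xi=\xi_0+\eta/r$
and integrate by parts $d$ times. The kernel is then seen to be
$O\big((1+|t|/R)^d\omega_r(x+t\nabla\phi(\xi_0))\big)$, and we apply the
Cauchy--Schwarz inequality.
\end{proof}

The plates of the graph of a function $\phi$ will be written as
\[
\Pi_\phi(\xi_0,\delta,A)=\big\{(\xi,\tau):|\xi-\xi_0|\le A\sqrt\delta,\
|\tau-\phi(\xi_0)-\nabla\phi(\xi_0)\cdot(\xi-\xi_0)|\le A\delta\big\}.
\]
We let $\phi_0(\xi)=|\xi|^2/2$, and quote the following theorem.

\medskip
\noindent{\bf The Bourgain--Demeter inequality.} \cite[Theorem 1.1]{BD}.
\emph{Let $q=2+4/n$. Suppose that the points $\xi_k$ are $\sqrt\delta$-separated
and lie in a fixed ball, and that
$\supp\widehat{f_k}\subset\Pi_{\phi_0}(\xi_k,\delta,A)$. Then}
\begin{equation}\label{BD}
\Big\|\sum_kf_k\Big\|_q\leps\Big(\sum_k\|f_k\|_q^2\Big)^{1/2}.
\end{equation}

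The next proposition is a weighted form of the refined decoupling theorem in
\cite{GIOW}, and is proved by the same kind of iteration.

\begin{proposition}\label{weighted}
Fix an integer $m\ge1$ and let $K$ be the least integer with $K^m\ge r$. Let
$g\in L^2(\bbR^n)$ be nonzero, with spectrum in a fixed ball. Put $g_k=P_kg$,
$\xi_k=k/r$, and
\[
w_k(x,t)=(|g_k|^2*\omega_{Kr})(x+t\xi_k),\qquad W=\sum_kw_k .
\]
Then, with $q=2+4/n$,
\[
\int_{X_R}|U(t)g(x)|^q\,W(x,t)^{-2/n}\,dx\,dt\leps K^2R\,\|g\|_2^2 .
\]
\end{proposition}

\begin{proof}
Let $\kappa=2/n=q/2-1$. We discard the indices with $g_k=0$, so that every $w_k$
is strictly positive. Choose $\psi\in\cS(\bbR)$ with $|\psi|\ge1$ on $[-1,1]$
and $\widehat\psi$ compactly supported, and put $v_k=\psi(t/R)U(t)g_k$.

A cube of generation $j$, $0\le j\le m$, is a set $I=K^j(l+[0,1)^n)$,
$l\in\bbZ^n$, which contains at least one of the remaining indices. We write
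\[
\xi_I=K^jl/r,\qquad v_I=\sum_{k\in I}v_k,\qquad W_I=\sum_{k\in I}w_k .
\]
We claim that if $I$ has generation $j\ge1$, and $J$ runs over its subcubes of
generation $j-1$, then
\begin{equation}\label{step}
\int|v_I|^qW_I^{-\kappa}\leps\sum_J\int|v_J|^qW_J^{-\kappa}.
\end{equation}

Let $\sigma=K^j/r$ and
\[
L(x,t)=\big(\sigma K^{-2}(x+t\xi_I),\ \sigma^2K^{-2}t\big).
\]
For $k\in I$ we have $|\xi_k-\xi_I|\lc\sigma$. Since $\sigma\ge K/r$, it follows
that
\[
|x+t\xi_k|\lc K^2\sigma^{-1}|Lz|\le Kr\,|Lz| .
\]
By \eqref{omega}, therefore,
\begin{equation}\label{slow}
W_J(z)\lc\big(1+|L(z-z')|\big)^d\,W_J(z')\qquad\text{for all }z,z',
\end{equation}
and the same holds for $W_I=\sum_JW_J$.

Take $\Psi\in\cS(\bbR^d)$ with $|\Psi|\ge1$ on $[0,1]^d$ and $\widehat\Psi$
compactly supported. For $a\in\bbZ^d$ put $\Psi_a(z)=\Psi(Lz-a)$ and
$z_a=L^{-1}a$. The spectrum of $\Psi_a$ consists of points $(\eta,\lambda)$ with
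$|\eta|\lc\sigma K^{-2}$ and $|\lambda-\eta\cdot\xi_I|\lc\sigma^2K^{-2}$. As
$\sigma/K\ge1/r$, the spectrum of $\Psi_av_J$ therefore lies in
$\Pi_{\phi_0}(\xi_J,\sigma^2K^{-2},C)$. The parabolic rescaling which maps
$\xi_I+[0,\sigma]^n$ to the unit cube turns these sets into plates with
$\delta=K^{-2}$. By \eqref{BD} and H\"older's inequality,
\[
\|\Psi_av_I\|_q^q\leps\Big(\sum_J\|\Psi_av_J\|_q^2\Big)^{q/2}
\le W_I(z_a)^\kappa\sum_JW_J(z_a)^{-\kappa}\|\Psi_av_J\|_q^q .
\]
Divide by $W_I(z_a)^\kappa$ and sum over $a$. By \eqref{slow} and the decay of
$\Psi$,
\[
W_I^{-\kappa}\lc\sum_aW_I(z_a)^{-\kappa}|\Psi_a|^q,\qquad
\sum_aW_J(z_a)^{-\kappa}|\Psi_a|^q\lc W_J^{-\kappa}.
\]
This proves \eqref{step}.

There are $O(1)$ cubes of generation $m$, and $W\ge W_I$ for each of them. Thus
$m$ applications of \eqref{step} give
\[
\int_{X_R}|U(t)g|^qW^{-\kappa}\leps\sum_k\int|v_k|^qw_k^{-\kappa}.
\]
Lemma \ref{basic}(iii), \eqref{omega} and the decay of $\psi$ show that
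$|v_k|^2\lc K^nw_k$. The last sum is therefore at most a constant times
$K^{n\kappa}\sum_k\|v_k\|_2^2\lc K^2R\|g\|_2^2$.
\end{proof}

\section{An improvement of the local smoothing estimate}\label{three}

In this section $2\le p<\infty$, and we work under the following assumption.

\medskip
\noindent{\bf Hypothesis $\boldsymbol{\LS(p)}$.}
\emph{For every $\chi\in C_0^\infty(\bbR^n)$,}
\begin{equation}\label{LS}
\|U(t)\chi(D)g\|_{L^p(X_R)}\leps R^{1/p}\|g\|_p .
\end{equation}

\medskip
We shall show that $\|g\|_p$ can be replaced by the smaller norm $\|g\|_{p,r}$,
which does not see concentration below the scale $r=\sqrt R$.

\begin{proposition}\label{improved}
Suppose that $\LS(p)$ holds. Then for every $\chi\in C_0^\infty(\bbR^n)$ and
$g\in L^2(\bbR^n)$,
\[
\|U(t)\chi(D)g\|_{L^p(X_R)}\leps R^{1/p}\|g\|_{p,r}.
\]
\end{proposition}

We first record two simple facts. By Khinchin's inequality, \eqref{LS} implies
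\begin{equation}\label{vv}
\Big\|\Big(\sum_k|U(t)h_k|^2\Big)^{1/2}\Big\|_{L^p(X_R)}
\leps R^{1/p}\Big\|\Big(\sum_k|h_k|^2\Big)^{1/2}\Big\|_p
\end{equation}
for functions $h_k$ with spectra in a fixed ball.

Next, integration by parts shows that the kernel of $U(t)\chi(D)$ is
$O(|x|^{-d})$, and hence $O(\omega_r(x))$, when $|t|\le2R$ and $|x|\ge C_\chi R$.
Tile $\bbR^n$ by cubes $Q$ of side $R$, and let $Q^*$ be the concentric dilate of
$Q$ by a large constant. Then
\begin{equation}\label{loc}
|U(t)\chi(D)g(x)|\le|U(t)\chi(D)(g1_{Q^*})(x)|+C(|g|^2*\omega_r)^{1/2}(x)
\end{equation}
for $x\in Q$ and $|t|\le2R$. This second fact does not use $\LS(p)$.

The main point is the following decomposition.

\begin{lemma}\label{split}
Suppose that $\LS(p)$ holds, and fix $\eta>0$. For every $g\in L^2(\bbR^n)$ with
spectrum in a fixed ball, there are a time $t_0\in[-R,R]$ and a decomposition
$U(t_0)g=g'+g''$ such that
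\[
\|g'\|_p\leps R^\eta\|g\|_{p,r},\qquad
\|g''\|_{p,r}\leps\|g\|_{p,r},\qquad
\|g''\|_2\lc R^{-\eta/n}\|g\|_2 .
\]
\end{lemma}

\begin{proof}
We may assume that $g\ne0$. Use the notation of Proposition \ref{weighted} with
$m\ge n/\eta$, so that $K^2\lc R^{\eta/n}$. Let
\[
E_t=\{x:|U(t)g(x)|^2>R^{2\eta}W(x,t)\}.
\]
On $E_t$ we have $|U(t)g|^2\le R^{-4\eta/n}|U(t)g|^qW^{-2/n}$. Proposition
\ref{weighted}, with $\eps=\eta/n$, yields
\begin{equation}\label{avg1}
\frac1{2R}\int_{-R}^R\int_{E_t}|U(t)g|^2\,dx\,dt\lc R^{-2\eta/n}\|g\|_2^2 .
\end{equation}
Let $\Sigma(t)=\|(\sum_k|U(t)g_k|^2)^{1/2}\|_{L^p(\bbR^n)}$. By \eqref{vv} and
Lemma \ref{basic}(ii),
\begin{equation}\label{avg2}
\frac1{2R}\int_{-R}^R\Sigma(t)^p\,dt\leps\|g\|_{p,r}^p .
\end{equation}
By Chebyshev's inequality there is a time $t_0$ at which each of the two
functions of $t$ averaged in \eqref{avg1} and \eqref{avg2} is at most three
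times its average. Set
\[
g''=1_{E_{t_0}}U(t_0)g,\qquad g'=U(t_0)g-g''.
\]
The bound for $\|g''\|_2$ follows from \eqref{avg1}. By Lemma \ref{basic}(i),
\[
\|g''\|_{p,r}\le\|U(t_0)g\|_{p,r}\lc\Sigma(t_0)\leps\|g\|_{p,r}.
\]

To estimate $g'$, apply Lemma \ref{basic}(iii) to $g_k=U(-t_0)U(t_0)g_k$. This
gives $|g_k(x)|^2\lc(|U(t_0)g_k|^2*\omega_r)(x-t_0\xi_k)$, and so
\[
W(\cdot,t_0)\lc\Big(\sum_k|U(t_0)g_k|^2\Big)*\omega_{Kr}.
\]
Since $|g'|\le R^\eta W(\cdot,t_0)^{1/2}$, Young's inequality shows that
$\|g'\|_p\lc R^\eta\Sigma(t_0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{improved}]
Fix $\eta>0$. For $b\ge0$ let $\mathcal A(b)$ be the statement that, for every
$\chi\in C_0^\infty$ and $g\in L^2$,
\[
\|U(t)\chi(D)g\|_{L^p(X_R)}\leps
R^{1/p}\big(R^\eta\|g\|_{p,r}+R^{-b}\|g\|_2\big).
\]
Bernstein's inequality and conservation of the $L^2$ norm give $\mathcal A(0)$.

Assume $\mathcal A(b)$. Apply Lemma \ref{split} to $\chi(D)g$, and choose
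$\widetilde\chi\in C_0^\infty$ equal to $1$ on the support of $\chi$. Then
\[
U(t)\chi(D)g=U(t-t_0)\widetilde\chi(D)g'+U(t-t_0)\widetilde\chi(D)g'',
\]
and $|t-t_0|\le2R$ on $X_R$. We estimate the first term by \eqref{LS} and the
second by $\mathcal A(b)$, in both cases with $2R$ and $\widetilde\chi$ in place
of $R$ and $\chi$. In view of \eqref{mono} and Lemma \ref{split}, the result is
$\mathcal A(b+\eta/n)$. After a number of steps which depends only on $n$ and
$\eta$, we arrive at $\mathcal A(n/2)$.

If $g$ is supported in one of the cubes $Q^*$, then
\[
\|g\|_2^2\lc\int_{2Q^*}|g|^2*\omega_r\lc R^{n}\|g\|_{p,r}^2 .
\]
For such $g$, therefore,
$\|U(t)\chi(D)g\|_{L^p(X_R)}\leps R^{1/p+\eta}\|g\|_{p,r}$. The same bound for
general $g$ follows from \eqref{loc}, because $p\ge2$ implies
\[
\sum_Q\|g1_{Q^*}\|_{p,r}^p\le
\int\Big(\sum_Q|g1_{Q^*}|^2*\omega_r\Big)^{p/2}\lc\|g\|_{p,r}^p .
\]
Since $\eta$ is arbitrary, the proof is complete.
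\end{proof}

\begin{corollary}\label{parab}
Suppose that $\LS(p)$ holds. Let the points $\xi_k$ be $\sqrt\delta$-separated
and lie in a fixed ball, and let
$\supp\widehat{f_k}\subset\Pi_{\phi_0}(\xi_k,\delta,A)$. Then
\[
\Big\|\sum_kf_k\Big\|_p\leps\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p .
\]
\end{corollary}

\begin{proof}
It suffices to consider Schwartz functions. Let $R=\delta^{-1}$ and
$f=\sum_kf_k$. On the support of $\widehat f$ we have
$|\tau-\phi_0(\xi)|\le2A^2/R$. Choose $\psi\in\cS(\bbR)$ with $\widehat\psi=1$
on $[-2A^2,2A^2]$, and $\chi\in C_0^\infty$ with $\chi(\xi)=1$ on the support of
$\widehat f$. Taking Fourier transforms, one verifies that
\[
f(\cdot,t)=\int R^{-1}\psi(u/R)\,U(u)\chi(D)f(\cdot,t-u)\,du .
\]
By H\"older's inequality and Fubini's theorem,
\[
\|f\|_p^p\lc\iint R^{-1}|\psi(u/R)|\,
\big\|U(u)\chi(D)f(\cdot,s)\big\|_p^p\,du\,ds .
\]
Apply Proposition \ref{improved} on the intervals $|u|\le2^jR$, $j\ge0$, and use
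\eqref{mono} and the decay of $\psi$. We obtain
\[
\|f\|_p^p\leps\int\|f(\cdot,s)\|_{p,r}^p\,ds .
\]
Lemma \ref{basic}(i), applied for each $s$, finishes the proof.
\end{proof}

\section{Square functions for general elliptic surfaces}\label{four}

The conclusion of Corollary \ref{parab} extends at once in two ways. First, the
separation condition can be relaxed: it is enough that each ball of radius
$\sqrt\delta$ contain $O(1)$ centers, counted with multiplicity. Indeed, such a
family splits into $O(1)$ separated families. Second, by a linear change of
variables we may replace $\phi_0$ by
\[
q_H(\xi)=\tfrac12H\xi\cdot\xi ,
\]
uniformly for $H$ in a compact set of positive definite matrices.

\begin{proposition}\label{transfer}
Let $2\le p<\infty$ and suppose that the conclusion of Corollary \ref{parab}
holds. Then \eqref{sq} holds, with the same $p$, for every elliptic $S$.
\end{proposition}

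\begin{proof}
We split $S$ into finitely many parts and rotate each of them. We may then
assume that $\zeta_k=(\xi_k,\phi(\xi_k))$, where $\phi\in C^{2,\gamma}$ has
positive definite Hessian on a closed ball $B$. The points $\xi_k\in B$ are
$c\sqrt\delta$-separated and, after enlarging $A$,
$\supp\widehat{f_k}\subset\Pi_\phi(\xi_k,\delta,A)$.

Fix a large integer $m$ and let $K$ be the least integer with
$K^m\ge\delta^{-1/2}$. We may suppose that $\delta$ is small in terms of $m$.
Divide $B$ into $O(K^{2n/\gamma})$ convex sets by intersecting it with cubes of
side $K^{-2/\gamma}$. On each such set $\Omega$ there is a positive definite
matrix $H$, a value of the Hessian, with
\begin{equation}\label{hess}
|\nabla^2\phi-H|\lc K^{-2}\quad\text{on }\Omega .
\end{equation}
We shall prove \eqref{sq} when all $\xi_k$ lie in one set $\Omega$. The triangle
inequality then gives the general case with an additional factor
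$O(K^{2n/\gamma})=O(\delta^{-n/(\gamma m)})$. This is acceptable, since $m$ is
arbitrary.

For $0\le j\le m$ consider the grid of half-open cubes of side
$\sigma_j=K^j\sqrt\delta$. These grids are nested. For each cube $I$ containing
at least one point $\xi_k$, let $\xi_I$ be one of these points, and put
\[
f_I=\sum_{\xi_k\in I}f_k,\qquad
G_j=\Big\|\Big(\sum_{I\text{ of side }\sigma_j}|f_I|^2\Big)^{1/2}\Big\|_p .
\]
Clearly $\|\sum_kf_k\|_p\lc G_m$ and $G_0\lc\|(\sum_k|f_k|^2)^{1/2}\|_p$. As $m$
is fixed, it is enough to show that
\begin{equation}\label{onestep}
G_j\leps G_{j-1},\qquad 1\le j\le m .
\end{equation}

Let $\sigma=\sigma_j$ and $\sigma'=\sigma/K$, so that $\sqrt\delta\le\sigma'<1$.
In what follows $I$ has side $\sigma$, and $J\subset I$ has side $\sigma'$. By
Taylor's formula,
\begin{equation}\label{suppJ}
\supp\widehat{f_J}\subset\Pi_\phi(\xi_J,\sigma'^2,C).
\end{equation}
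Define
\[
a_I=H^{-1}\nabla\phi(\xi_I),\qquad
b_I=\big(a_I-\xi_I,\ q_H(a_I)-\phi(\xi_I)\big),\qquad
c_J=a_I+\xi_J-\xi_I .
\]
Translation by $b_I$ takes the point of the graph of $\phi$ above $\xi_I$ to the
point of the graph of $q_H$ which has the same normal. With $h=\xi_J-\xi_I$ we
have
\[
q_H(c_J)-q_H(a_I)=\nabla\phi(\xi_I)\cdot h+\tfrac12Hh\cdot h,\qquad
\nabla q_H(c_J)=\nabla\phi(\xi_I)+Hh .
\]
Since $\Omega$ is convex and $|h|\lc\sigma$, it follows from \eqref{hess} that
\begin{align*}
\big|\phi(\xi_J)-\phi(\xi_I)-q_H(c_J)+q_H(a_I)\big|&\lc K^{-2}\sigma^2=\sigma'^2,\\
\big|\nabla\phi(\xi_J)-\nabla q_H(c_J)\big|&\lc K^{-2}\sigma\le\sigma' .
\end{align*}
Together with \eqref{suppJ}, these bounds show that the spectrum of
$e^{iz\cdot b_I}f_J$ is contained in $\Pi_{q_H}(c_J,\sigma'^2,C')$.

The centers $c_J$ lie in a fixed ball, and each ball of radius $\sigma'$
contains $O(1)$ of them. To see the latter, note that $|c_J-a_I|\lc\sigma$ and
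that, by the uniform convexity of $\phi$,
\[
|a_I-a_{\tilde I}|\gtrsim|\xi_I-\xi_{\tilde I}| .
\]
Hence only $O(1)$ cubes $I$ contribute centers to a given ball of radius
$\sigma'$. For each of them the points $c_J$ are translates of the points
$\xi_J$ by a single vector, so only $O(1)$ cubes $J\subset I$ contribute.

We may thus apply the inequality for $q_H$, at scale $\sigma'^2\ge\delta$, to the
functions $\epsilon_Ie^{iz\cdot b_I}f_J$, for any choice of signs $\epsilon_I$.
We get
\[
\Big\|\sum_I\epsilon_Ie^{iz\cdot b_I}f_I\Big\|_p
\leps\Big\|\Big(\sum_J|f_J|^2\Big)^{1/2}\Big\|_p=G_{j-1}.
\]
Averaging the $p$-th power over the signs and using Khinchin's inequality gives
\eqref{onestep}.
\end{proof}

\section{Proof of Theorems \ref{equiv} and \ref{main}}\label{five}

Here $p=p_d$, so that
\[
\frac p2-1=\frac1n,\qquad \frac n2-\frac np=\frac1p,\qquad \frac{2n+2}p=n .
\]
Statement (b) of Theorem \ref{equiv} is $\LS(p_d)$. To verify it, it suffices to
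show that
\begin{equation}\label{dyadic}
\int_R^{2R}\|U(t)\chi(D)g\|_p^p\,dt\leps R\,\|g\|_p^p,\qquad R\ge1,
\end{equation}
for all $\chi$. Indeed, the range $|t|\le1$ is trivial, negative times are
handled by complex conjugation, and one sums over dyadic intervals. We write
$E_\phi h(x,t)=\int e^{i(x\cdot\xi+t\phi(\xi))}h(\xi)\,d\xi$.

\begin{proof}[Proof that {\rm(b)} implies {\rm(c)}]
The hypothesis $\LS(2)$ is trivially true, and \eqref{LS} is an estimate for a
linear operator. By interpolation it holds for every exponent in $[2,p_d]$. Now
apply Corollary \ref{parab} and Proposition \ref{transfer}.
\end{proof}

\begin{proof}[Proof that {\rm(c)} implies {\rm(a)}]
We show that \eqref{locext} holds for every elliptic $S$, following \cite{Ca2}.
We may assume that $S$ is the graph of a function $\phi$ with positive definite
Hessian over a ball $B$. In the integral defining $E_\phi h$, write
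$\xi=(k+s)/R$ with $k\in\bbZ^n$ and $s\in[0,1)^n$. By the inequalities of
Minkowski and H\"older in $s$, it is enough to prove
\begin{equation}\label{expsum}
\int_{|z|\le R}\Big|\sum_ka_ke^{iz\cdot\zeta_k}\Big|^pdz\leps
R^{n+2}\sum_k|a_k|^p,
\end{equation}
where $\zeta_k=(\xi_k,\phi(\xi_k))$ and the points $\xi_k\in B$ are
$R^{-1}$-separated.

Let $\Psi\in\cS(\bbR^d)$ have compactly supported Fourier transform and satisfy
$\Psi\ge1$ on a large ball centered at the origin. Put
\[
\Psi_k(x,t)=\Psi\big(R^{-1}(x+t\nabla\phi(\xi_k)),\,R^{-2}t\big).
\]
The spectrum of $e^{iz\cdot\zeta_k}\Psi_k$ lies in $\Pi_\phi(\xi_k,R^{-2},C)$.
The points $\nabla\phi(\xi_k)$ are $cR^{-1}$-separated, so that
\[
\sum_k|\Psi_k(x,t)|^2\lc\min\{R,R^2/|t|\}^n .
\]
By \eqref{sq} with $\delta=R^{-2}$ and H\"older's inequality,
\begin{equation}\label{bush}
\begin{split}
\Big\|\sum_ka_ke^{iz\cdot\zeta_k}\Psi_k\Big\|_p^p
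&\leps\sum_k|a_k|^p\int|\Psi_k|^2\Big(\sum_l|\Psi_l|^2\Big)^{1/n}dz\\
&\lc R^{n+2}\log(2R)\sum_k|a_k|^p .
\end{split}
\end{equation}
The functions $z\mapsto1/\Psi_k(Rz)$ have uniformly bounded derivatives on
$\{|z|\le2\}$. Multiplying them by a cutoff and using Fourier inversion, we can
write
\[
\Psi_k(z)^{-1}=\int c_k(\theta)e^{i\theta\cdot z/R}d\theta\quad\text{for }|z|\le R,
\qquad |c_k(\theta)|\lc(1+|\theta|)^{-d-1}.
\]
Thus \eqref{expsum} follows from \eqref{bush}, applied to the coefficients
$a_kc_k(\theta)$, and Minkowski's inequality.
\end{proof}

\begin{proof}[Proof that {\rm(a)} implies {\rm(b)}]
After an affine change of variables, $S$ contains the graph of a function
$\phi(\xi)=\phi_0(\xi)+O(|\xi|^3)$ over a neighborhood of the origin. Let $h$ be
supported in a fixed ball, and put $\phi_\mu(\xi)=\mu^{-2}\phi(\mu\xi)$ for
small $\mu>0$. Then
\[
E_{\phi_\mu}h(x,t)=\mu^{-n}E_\phi[h(\cdot/\mu)](x/\mu,t/\mu^2).
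\]
Since $(2n+2)/p=n$, inequality \eqref{locext} gives
$\|E_{\phi_\mu}h\|_{L^p(\{|z|\le R\})}\le C_\eps(R/\mu^2)^\eps\|h\|_p$. Moreover
$|E_{\phi_\mu}h-E_{\phi_0}h|\lc R\mu\|h\|_1$ for $|z|\le R$. Choosing
$\mu=cR^{-d-1}$, we obtain
\begin{equation}\label{parext}
\|E_{\phi_0}h\|_{L^p(\{|z|\le R\})}\leps\|h\|_p .
\end{equation}

We now argue as in \cite{R}. By \eqref{loc} and translation invariance, it is
enough to prove \eqref{dyadic} with the $x$-integration restricted to a cube $Q$
of side $R$ centered at the origin, and for $g$ supported in $Q^*$. The kernel
of $\chi(D)$ decays rapidly, and $\|U(t)g\|_\infty\lc\|g\|_1$ for $t\ge1$.
Therefore
\[
\|U(t)\chi(D)g\|_{L^p(Q\times[R,2R])}\lc
\|U(t)g\|_{L^p(3Q\times[R,2R])}+\|g\|_p .
\]
With $h(\xi)=g(R\xi)$, the formula for the Schr\"odinger kernel shows that
\[
|U(t)g(x)|=c\,t^{-n/2}R^n\,\big|E_{\phi_0}h(Rx/t,-R^2/t)\big| .
\]
The map $(x,t)\mapsto(Rx/t,-R^2/t)$ sends $3Q\times[R,2R]$ injectively into
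$\{|z|\le CR\}$, with Jacobian comparable to $1$. So \eqref{parext} yields
\[
\|U(t)g\|_{L^p(3Q\times[R,2R])}\leps R^{n/2}\|h\|_p=R^{1/p}\|g\|_p .\qedhere
\]
\end{proof}

The last sentence of Theorem \ref{equiv} is proved in \S\ref{six}.

\begin{proof}[Proof of Theorem \ref{main}]
We deduce (b) from \eqref{wave}. By scaling, \eqref{wave} implies that
\[
\int_N^{2N}\|e^{it|D|}G\|_{L^p(\bbR^d)}^p\,dt\le C_\eps N^{1+\eps}\|G\|_p^p,
\qquad N\ge1,
\]
if $\widehat G$ is supported in $\{|\zeta|\le2\}$. Let $g\in\cS(\bbR^n)$ have
spectrum in the unit ball, and let $b\in\cS(\bbR)$ be nonzero with compact
spectrum. Take $G(x,y)=g(x)e^{iy}b(y/M)$ with $M$ large. As $M\to\infty$,
\[
e^{-iMy}\,(e^{it|D|}G)(x,My)\longrightarrow b(y)\,e^{it\langle D\rangle}g(x)
\]
pointwise, where $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. By Fatou's lemma,
\[
\int_N^{2N}\|e^{it\langle D\rangle}g\|_{L^p(\bbR^n)}^p\,dt
\le C_\eps N^{1+\eps}\|g\|_p^p .
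\]
Now let $g\in\cS(\bbR^n)$ be arbitrary. Apply this to $(\chi(D)g)(\mu\,\cdot)$
with $\mu=cR^{-1/2}$ and $N=R/\mu^2$, where $c$ is small in terms of $\chi$.
After a change of variables we get
\[
\int_R^{2R}\big\|e^{it\mu^{-2}\langle\mu D\rangle}\chi(D)g\big\|_p^p\,dt
\leps R\,\|g\|_p^p .
\]
Finally, $\mu^{-2}\langle\mu\xi\rangle=\mu^{-2}+\phi_0(\xi)+\mu^2e_\mu(\xi)$,
where the functions $e_\mu$ are uniformly bounded in $C^\infty$ near the support
of $\chi$. Let $\widetilde\chi$ be a cutoff equal to $1$ on that support. The
multipliers $e^{-it\mu^2e_\mu}\widetilde\chi$, $|t|\le2R$, have kernels which
are uniformly bounded in $L^1$. This proves \eqref{dyadic}, and hence (b) and
(c).
\end{proof}

\section{Proof of Corollary \ref{cor}}\label{six}

We use only the statements (b) and (c) of Theorem \ref{equiv}.

\begin{proof}[Proof of {\rm(i)} and {\rm(ii)}]
We saw in \S\ref{five} that \eqref{locext} holds for all elliptic surfaces.
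Tao's $\eps$-removal theorem states that, for a smooth elliptic surface,
\eqref{locext} for all $\eps>0$ implies $\|E_Sh\|_q\lc\|h\|_q$ for all $q>p$.
It is proved for the sphere in \cite[Theorem 1.2]{Ta}, and in a form which
covers our surfaces in \cite[\S12]{GHI}. This gives (i).

For (ii) we slice the cone as in \cite{N}. Up to a smooth density, the extension
operator of $\Gamma$ is
\[
\int_1^2e^{isy}\,E_S[h(\cdot,s)](sz)\,ds,\qquad (z,y)\in\bbR^d\times\bbR .
\]
By the Hausdorff--Young and H\"older inequalities, its $L^q$ norm in $y$ is
bounded by a constant times $(\int_1^2|E_S[h(\cdot,s)](sz)|^qds)^{1/q}$. Now
integrate in $z$ and apply (i).
\end{proof}

\begin{proof}[Proof of {\rm(iii)}]
The case $p=2$ is trivial. So is the case $p=\infty$: the kernel of
$e^{it\phi(D)}\chi(D)$ is bounded in $L^2$ and decays rapidly for $|x|\ge CR$,
so its $L^1$ norm is $O(R^{n/2})$. By interpolation it remains to consider
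$p=p_d$.

We may assume that $R$ is large and that $\chi$ is supported in the interior of
a closed ball in $\Omega$. Let $g_k=P_k\chi(D)g$ and $\xi_k=k/r$. With $\psi$ as
in the proof of Proposition \ref{weighted}, the function
$\psi(t/R)e^{it\phi(D)}g_k$ has its spectrum in $\Pi_\phi(\xi_k,R^{-1},C)$. By
(c),
\begin{equation}\label{last}
\|e^{it\phi(D)}\chi(D)g\|_{L^p(X_R)}\leps
\Big\|\psi(t/R)\Big(\sum_k|e^{it\phi(D)}g_k|^2\Big)^{1/2}\Big\|_{L^p(\bbR^d)} .
\end{equation}
Put $h_k(x)=e^{ix\cdot(\nabla\phi(\xi_k)-\xi_k)}g_k(x)$. Then $|h_k|=|g_k|$, and
the spectrum of $h_k$ is within $O(1/r)$ of $\nabla\phi(\xi_k)$. Apply Lemma
\ref{basic}(iii) first to $e^{it\phi(D)}g_k$ and then to $h_k=U(-t)U(t)h_k$. The
two translations cancel, and we obtain
\[
|e^{it\phi(D)}g_k|^2\lc(1+|t|/R)^{4d}\,|U(t)h_k|^2*\omega_r .
\]
Now use Young's inequality, \eqref{vv} on the sets $X_{2^jR}$, and the decay of
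$\psi$. The right side of \eqref{last} is
\[
\leps R^{1/p}\Big\|\Big(\sum_k|g_k|^2\Big)^{1/2}\Big\|_p\lc R^{1/p}\|g\|_p ,
\]
where the last step follows from Lemma \ref{basic}(ii) and \eqref{mono}.
\end{proof}

\begin{proof}[Proof of {\rm(iv)}]
By duality we may take $p\ge2$. The part of the multiplier supported away from
$\{\rho=1\}$ has an integrable kernel. Near a point of $\{\rho=1\}$ we can
rotate so that $1-\rho$ is the product of $\tau-\phi(\xi)$ and a positive smooth
function, with $\phi$ as in (iii). By a partition of unity it is therefore
enough to treat
\[
\chi(\xi)\,\widehat\kappa(\tau-\phi(\xi)),\qquad
\widehat\kappa(u)=u_+^\lambda\chi_1(u),\quad\chi_1\in C_0^\infty(\bbR).
\]
Here $|\kappa(u)|\lc(1+|u|)^{-1-\lambda}$, and the corresponding operator is
\[
Tf(\cdot,t)=\int\kappa(u)\,e^{iu\phi(D)}\chi(D)f(\cdot,t-u)\,du .
\]
Let $T_R$ be the part with $1+|u|\approx R$, where $R\ge1$ is dyadic. For
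$p<\infty$, H\"older's inequality, Fubini's theorem and \eqref{disp} give
\begin{align*}
\|T_Rf\|_p^p&\lc R^{-\lambda p-1}\int\int_{|u|\lc R}
\big\|e^{iu\phi(D)}\chi(D)f(\cdot,s)\big\|_p^p\,du\,ds\\
&\leps R^{(\max\{\alpha(p),0\}-\lambda)p}\,\|f\|_p^p .
\end{align*}
For $p=\infty$ the corresponding bound follows directly from \eqref{disp}. Since
$\lambda>\max\{\alpha(p),0\}$, we can sum over $R$.
\end{proof}

\end{document}
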